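\documentclass[11pt]{article}
\usepackage{times}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\DeclareMathOperator*{\avg}{avg}
\newcommand\eps{\varepsilon}
\newcommand\flatten{\texttt{flatten}}
\newcommand\randomcut{\texttt{random-cut}}
\newcommand\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Better approximation of maximum clique and chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well the maximum clique and the chromatic number of an $n$-vertex graph can be approximated in polynomial time. The known algorithms beat the trivial ratio $n$ by only a polylogarithmic factor, and it has long been open whether a larger saving is possible. We show that it is. Given a graph with a clique of size $n/k$, our randomized algorithm finds a clique of size $\Omega(n^{(1-\eps)/\log (2k)})$ in time $k^{O(\log k)}n^{O(1)}$, for any fixed $\eps>0$.

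The running time is polynomial up to $k=2^{O(\sqrt{\log n})}$, and this yields the approximation ratio $O(n/2^{(2-\eps)\sqrt{\log n}})$ for both problems. The previous ratio was $O(n(\log\log n)^2/\log^3 n)$, due to Feige (2004) for clique and to Halld\'orsson (1993) for chromatic number. We also get the ratio $n/2^{\Omega(\sqrt{\log n})}$ for independent set and coloring in $r$-uniform hypergraphs, for every fixed $r$.
\end{abstract}

\section{Introduction}

Maximum clique and chromatic number both appear on Karp's 1972 list of NP-complete problems \cite{Karp72}. We ask how well they can be approximated in polynomial time on arbitrary graphs with $n$ vertices. The cliques of a graph are the independent sets of its complement, and we will mostly speak of independent sets.

A ratio of $n$ is trivial for both problems, so an algorithm is judged by the factor that it saves over $n$. For coloring, Johnson \cite{Joh74} obtained the ratio $O(n/\log n)$ in 1974.\footnote{All logarithms are binary.} Wigderson \cite{Wig83} reduced it to $O(n(\log\log n/\log n)^2)$ in 1983, and Berger and Rompel \cite{BR90} reduced it to $O(n(\log\log n/\log n)^3)$ in 1990. For independent set, Boppana and Halld\'orsson \cite{BH92} reached $O(n/\log^2 n)$ in 1992. Building on their algorithm, Halld\'orsson \cite{Hal93} obtained
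\begin{equation}\label{eq:old}
O\bigl(n(\log\log n)^2/\log^3 n\bigr)
\end{equation}
for coloring in 1993, and Feige \cite{Fei04} obtained the same ratio for independent set in 2004. To our knowledge, \eqref{eq:old} has remained the best bound for both problems.

As for hardness, H{\aa}stad \cite{Has99} and Feige and Kilian \cite{FK98} ruled out the ratio $n^{1-\eps}$ for clique and coloring, respectively, and Zuckerman \cite{Zuc07} derandomized their reductions. Khot and Ponnuswami \cite{KP06} ruled out the ratio $n/2^{(\log n)^{3/4+\eps}}$, unless NP has randomized quasi-polynomial time algorithms. There are also integrality gaps for semidefinite programming (SDP). The gap is $n/\log^{O(1)}n$ for the vector chromatic number \cite{FLS04}, at least $n/2^{O(\sqrt{\log n})}$ for the Lov\'asz $\vartheta$-function \cite{Fei97}, and at least $n/2^{O(\sqrt{\log n\log\log n})}$ after many levels of the Lasserre hierarchy \cite{Tul09}. These results leave a basic question open. Is the best possible saving polylogarithmic, or is it of the form $2^{(\log n)^{\Omega(1)}}$?

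\subsection{Graphs with large independent sets and our main result}

We show that the second alternative holds. To explain the obstacle, suppose that the maximum independent set has size $n/k$. If we find an independent set of size $t$, then our ratio is $n/(kt)$. For large $k$, a single vertex is already a good answer, so everything depends on the value of $t$ that we can guarantee for small $k$.

\paragraph{Combinatorial bounds}
For constant $k$, the algorithm from \cite{BH92} gives
\begin{equation}\label{eq:ramsey}
t=n^{\Theta(1/k)}.
\end{equation}
An exponent of order $1/k$ is useless once $k$ reaches $\log n$. Feige's improvement concerns this range. For $k=\log^{O(1)}n$, he gets $t=\Omega((\log n/\log\log n)^2)$.

\paragraph{Bounds from SDP}
Alon and Kahale \cite{AK98} used the $\vartheta$-function to raise the exponent in \eqref{eq:ramsey} from about $1/k$ to about $3/k$. This is a polynomial gain for constant $k$, but the bound still gives out around $k=\log n$.

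\paragraph{Our result}
We get an exponent of order $1/\log k$, with a running time that allows $k$ to grow far beyond any power of $\log n$.

\begin{theorem}\label{thm:main}
Fix $\eps>0$. Given an integer $k\geq 2$ and an $n$-vertex graph with an independent set of size at least $n/k$, we can with high probability find an independent set of size $\Omega(n^{(1-\eps)/\log(2k)})$ in time $k^{O(\log k)}n^{O(1)}$.
\end{theorem}

For $k=\log^{O(1)}n$, this gives $t=n^{\Omega(1/\log\log n)}$ in place of Feige's $(\log n/\log\log n)^2$. It is essential that the exponent of $n$ in the running time does not depend on $k$. The algorithm stays polynomial up to $k=2^{O(\sqrt{\log n})}$, which is where $k$ and $t$ balance.

\begin{theorem}\label{thm:ratio}
For every fixed $\eps>0$, maximum clique, maximum independent set and minimum coloring can be approximated within a factor $O(n/2^{(2-\eps)\sqrt{\log n}})$ in randomized polynomial time.
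\end{theorem}

The same algorithm works for $r$-uniform hypergraphs. There a vertex set is independent if it contains no edge, and a coloring is a partition into independent sets.

\begin{theorem}\label{thm:hyper}
For every fixed $r\geq 3$ there is a constant $c>0$ such that Theorem \ref{thm:main} holds for $r$-uniform hypergraphs with the size bound $\Omega(n^{c/\log(2k)})$. Maximum independent set and minimum coloring of $r$-uniform hypergraphs can be approximated within a factor $O(n/2^{2\sqrt{c\log n}})$ in randomized polynomial time.
\end{theorem}

The earlier ratios that we know for hypergraphs are $O(n/\log n)$ for independent set \cite{Hal00} and $O(n(\log\log n/\log n)^2)$ for coloring \cite{KS03}. For $r=3$ and constant $k$, Chlamtac and Singh \cite{CS08} find an independent set of size $n^{\Omega(1/k^2)}$.

Our results have two limitations. First, they use randomness. Deterministically, we get the weaker ratio $n/2^{\Omega((\log n)^{1/3})}$ (Theorem \ref{thm:det}), which still saves more than any power of $\log n$. Second, we do not close the gap to the hardness bound of \cite{KP06}. However, any improvement beyond the constant in front of $\sqrt{\log n}$ would have a strong consequence. By a reduction of Blum \cite{Blum91}, recalled in Proposition \ref{prop:blum}, the ratio $n/2^{\omega(\sqrt{\log n})}$ would let us color 3-colorable graphs with $O(n^{\gamma})$ colors in quasi-polynomial time, for every $\gamma>0$. For comparison, the recent polynomial time algorithm of Deguchi et al.\ \cite{DKYY26} uses $O(n^{0.1537})$ colors.

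\paragraph{Techniques}
Our recursion resembles the method of \emph{side cuts}, which Kawarabayashi, Thorup and Yoneda \cite{KTY24} introduced for coloring 3-colorable graphs. Their algorithm passes through a nested sequence of subproblems. Each round offers one principal candidate for the next subproblem, and also a family of side cuts, each defined by a single vertex. Counting pairs of vertices in two ways shows that if all side cuts are poor, then the principal candidate is good. Our rounds rest on a dichotomy of the same kind (Lemma \ref{lem:side}). Their lemmas depend on 3-colorability, and we use none of them directly.

A side cut in \cite{KTY24} is taken from the second neighborhood of a vertex, that is, from a row of the squared adjacency matrix. For us this matrix is too weak. A second neighborhood is only guaranteed to raise the density of a color class from $1/k$ to about $1/(k-1)$ \cite{Blum94}, so we would need order $k$ rounds. We take our side cuts from the rows of a different nonnegative positive semidefinite matrix $K$. Among all such matrices that vanish on the edges and have average entry $1$, we choose the one of least $\ell_p$-norm, where $p\approx\log t$. This matrix has two properties.
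\begin{itemize}
\item If we fail to find an independent set of size $t$, then there are many edges, so $K$ has many entries far below the average. Positive semidefiniteness then forces entries above the average, so the norm of $K$ is bounded away from $1$.
\item Since the norm cannot be reduced, the large entries of $K$ are over-represented inside \emph{every} independent set.
\end{itemize}
The double count turns the second property into a cut in which a true independent set is denser by a constant factor. Thus $O(\log k)$ rounds suffice. It also shows that a random cut works with probability $\Omega(1/(k^2\log n))$, which gives the running time. Each round solves a fresh convex program of polynomial size, and no SDP hierarchy is needed.

Both properties have predecessors. The first is a form of the positivity argument of Kelley and Meka \cite{KM23}, which was carried over to matrices and graphs in \cite{KLM24,AFKLM24}. Those papers also trade size against density, as we do. Minimizing a norm over a relaxation, so that the optimum correlates with every true solution, is a device from list-decodable regression \cite{KKK19,RY20}. Finally, passing to the vertices that an SDP solution correlates with a given vertex is familiar from \cite{Chl07,CS08}.

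\section{Preliminaries}

We treat graphs and hypergraphs together. The input $G=(V,E)$ is an $r$-uniform hypergraph on $n$ vertices, where $r\geq 2$ is fixed. A reader interested only in graphs can set $r=2$ throughout. We also fix a rational $\eps\in(0,1]$. Hidden constants may depend on $r$ and $\eps$, but never on $k$. For $S\subseteq V$, let $e(S)$ be the number of edges contained in $S$.

We write $\avg_X g$ for the average of a function $g$ over a finite set $X$. All norms are normalized, so if $g$ has domain $X$, then $\|g\|_p=(\avg_X|g|^p)^{1/p}$. We abbreviate positive semidefinite to PSD. We will use that $2^x\leq 1+x$ and $2^{-x}\leq 1-x/2$ for $x\in[0,1]$.

\paragraph{Progress}
We aim for an independent set of some integer size $t\geq 1$. Borrowing a word from Blum \cite{Blum94}, we say that we make \emph{progress} when we find one. A set $S\subseteq V$ is \emph{sparse} if
\[
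|S|\geq 2t\qquad\text{and}\qquad e(S)\leq t\,\bigl(|S|/(2t)\bigr)^r .
\]

\begin{lemma}\label{lem:progress}
Given a sparse set, we can make progress in deterministic polynomial time.
\end{lemma}
\begin{proof}
This is the usual deletion argument. Keep each vertex of the sparse set $S$ independently with probability $2t/|S|$. In expectation, the number of kept vertices exceeds the number of edges among them by at least $2t-t=t$. The method of conditional expectations finds an outcome with excess at least $t$. Now delete one vertex from each surviving edge.
\end{proof}

\paragraph{Convex minimization}
We use the ellipsoid method in the following form.

\begin{lemma}[{see \cite[Theorem 4.3.13]{GLS88}}]\label{lem:gls}
Let $C\subseteq\mathbb R^D$ be a compact convex set with a polynomial time membership test. Suppose that we are given a rational ball contained in $C$, and a rational $R$ such that $C$ lies within distance $R$ of the origin. Let $F:\mathbb R^D\to\mathbb R$ be convex, computable in polynomial time at rational points, and $\Lambda$-Lipschitz within distance $R+1$ of the origin. For rational $\kappa>0$, we can find a rational $y\in C$ with $F(y)\leq\min_C F+\kappa$. The time is polynomial in $D$ and the encoding lengths of the ball, $R$, $\Lambda$ and $\kappa$.
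\end{lemma}

The statement in \cite{GLS88} returns a point within distance $\kappa'$ of $C$, and compares it with the points at depth at least $\kappa'$ in $C$. Let $R_0$ be the radius of the given ball. Moving a fraction $\kappa'/R_0$ of the way to its center takes the returned point into $C$, and takes a true minimizer to depth $\kappa'$. Each move changes $F$ by $O(\kappa'\Lambda R/R_0)$, so the form above follows.

\paragraph{Kernels}
Let $U\subseteq V$ have $m\geq 2$ vertices. A \emph{kernel} on $U$ is a function $K:U^r\to\mathbb R_{\geq 0}$, invariant under permutations of its arguments, such that
\begin{enumerate}
\item[(i)] $K(x)=0$ whenever the $r$ entries of $x$ form an edge;
\item[(ii)] for every $z\in U^{r-2}$, the matrix $(K(z,u,v))_{u,v\in U}$ is PSD;
\item[(iii)] $\avg_{U^r}K=1$.
\end{enumerate}
For graphs, a kernel is a nonnegative PSD matrix that vanishes on the edges and has average $1$. Up to scaling, these are the feasible matrices in Schrijver's variant \cite{Sch79} of the $\vartheta$-function \cite{Lov79}.

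The kernels on $U$ form a convex set, and their values lie in $[0,m^r]$. Every nonempty independent set $J\subseteq U$ gives a kernel $K^J$, equal to $(m/|J|)^r$ on $J^r$ and to $0$ elsewhere.

For $0\leq j\leq r$ and $z\in U^j$, define the marginal $K_j(z)=\avg_{y\in U^{r-j}}K(z,y)$. Then $K_0=1$ and $K_r=K$, and Jensen's inequality gives
\begin{equation}\label{eq:marginal}
\|K_j\|_p\leq\|K\|_p\qquad\text{for all }p\geq 1.
\end{equation}

\section{Recursive search for a sparse set}\label{sec:algorithm}

We are given an integer $k\geq2$ such that $G$ has an independent set $I$ with $|I|\geq n/k$. We fix one such $I$ for the analysis. The algorithm does not know it. Our constants are
\begin{equation}\label{eq:constants}
\begin{array}{lll}
\eta=\eps/52, & c=1/(1+\eps) & \text{if } r=2,\\[2pt]
\eta=6^{-r}/2, & c=\eta/(2r) & \text{if } r\geq 3,
\end{array}
\qquad\text{and}\qquad \delta=\frac{\eta}{10r}.
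\end{equation}
The target $t$ will be a power of two, and we set
\begin{equation}\label{eq:p}
p=\left\lceil\frac{\log(16t)}{c}+\frac{3}{\delta^2}\right\rceil,\qquad q=\frac{p}{p-1}.
\end{equation}
Until we choose $t$ in Section \ref{sec:outer}, all we assume is the pre-condition
\begin{equation}\label{eq:pre}
n\geq 4t\,k^{p+1}.
\end{equation}
It implies $p\leq\log n$, so $p$th powers can be computed exactly in polynomial time.

Algorithm \ref{alg:main} shows one trial. A trial may fail, and the full algorithm repeats it many times. The subroutine \flatten\ is described next, and \randomcut\ is the subject of Section \ref{sec:cuts}.

\begin{algorithm}[ht]
\caption{One trial seeking an independent set of size $t$}\label{alg:main}
$U\leftarrow V$; \quad $d\leftarrow\lceil(\log k)/\delta\rceil+1$\;
\For{$i\leftarrow 1,\dots,d$}{
\lIf{$|U|<4t$}{\Return ``failure''}
$K\leftarrow\flatten(U)$\;
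$H\leftarrow\{u\in U\mid K_1(u)\geq 1-6\eta\}$\;
\lIf{$H$ is sparse}{\Return the independent set from Lemma \ref{lem:progress}}
$U\leftarrow\randomcut(U,K)$\;
}
\Return ``failure''\;
\end{algorithm}

\subsection{The flattest kernel}

The subroutine $\flatten(U)$ approximately minimizes $\|K\|_p$ over the kernels on $U$. We only need the following consequence of minimality.

\begin{lemma}\label{lem:flatten}
In polynomial time we can compute a rational kernel $K$ on $U$ such that every nonempty independent set $J\subseteq U$ satisfies
\begin{equation}\label{eq:optimal}
\avg_{J^r}K^{p-1}\geq\frac{\|K\|_p^p}{1+\delta}.
\end{equation}
Here and below, powers of $K$ are taken entry by entry.
\end{lemma}
\begin{proof}
Let $m=|U|$, $F(K)=\|K\|_p^p$ and $\kappa=\delta^2m^{-rp}/8$. We first show that \eqref{eq:optimal} holds for any kernel $K$ whose value $F(K)$ is within $\kappa$ of the minimum. Put
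\[
\Gamma=\avg_{U^r}\,K^{p-1}(K^J-K)=\avg_{J^r}K^{p-1}-F(K).
\]
For $s\in[0,1]$, the function $K+s(K^J-K)$ is a kernel. As a function of $s$, its $F$-value has derivative $p\Gamma$ at $0$, and second derivative at most $p^2m^{rp}$ on $[0,1]$. Therefore
\[
-\kappa\leq sp\,\Gamma+(sp)^2m^{rp}/2 .
\]
Taking $sp=\delta m^{-rp}/2$ gives $\Gamma\geq-\delta/2$. By (iii) we have $F(K)\geq 1$. Hence $\avg_{J^r}K^{p-1}\geq(1-\delta/2)F(K)\geq F(K)/(1+\delta)$.

It remains to find such a kernel with Lemma \ref{lem:gls}. We use one coordinate for each multiset of $r$ vertices of $U$ that is not an edge. Let $C$ be defined like the set of kernels, but with (iii) relaxed to $1\leq\avg K\leq 2$. Dividing a point of $C$ by its average gives a kernel and does not increase $F$, so it suffices to minimize over $C$. Membership in $C$ can be tested by Gaussian elimination, and we can take $R=m^{O(1)}$ and $\Lambda=m^{O(p)}$.

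We still need a ball inside $C$. For $x\in U^r$, let $\nu(x)$ count the pairs $i<j$ with $x_i=x_j$. Set $Z(x)=0$ if $x$ forms an edge, and $Z(x)=(2m)^{\nu(x)}$ otherwise. A tuple with a repeated vertex is never an edge, so the diagonal entries of each matrix $Z(z,\cdot,\cdot)$ are at least $2m$. For $u\neq v$ we have $\nu(z,u,u)+\nu(z,v,v)=2\nu(z,u,v)+2$. Thus, when the matrix is scaled symmetrically to have unit diagonal, its other entries lie in $[0,1/(2m)]$, and its eigenvalues are at least $1/2$. The unscaled matrix therefore has eigenvalues at least $m$. Consequently, changing each coordinate of $Z$ by at most $1$ preserves both nonnegativity and (ii). Let $\beta=3/(2\avg Z)\geq m^{-O(1)}$. Then $C$ contains the ball of radius $\min\{\beta,1/2\}$ around $\beta Z$.
\end{proof}

\section{Main cuts and side cuts}\label{sec:cuts}

We now describe the candidates for the next subproblem. Let $K=\flatten(U)$ and $m=|U|$. For $0\leq j\leq r$, the \emph{weight} of a tuple $z\in U^j$ is
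\[
w_j(z)=\avg_{y\in U^{r-j}}K(z,y)^p .
\]
Thus $w_0=\|K\|_p^p$ and $w_r=K^p$, and for $j<r$,
\begin{equation}\label{eq:tower}
w_j(z)=\avg_{v\in U}w_{j+1}(z,v).
\end{equation}

The \emph{admissible sizes} are the numbers $\min\{m,\lfloor(1+\delta)^i\rfloor\}$ for integers $i\geq 0$. There are $O(\log n)$ of them. For every integer $s\in[1,m]$, some admissible size lies in $[s,(1+\delta)s]$.

Given $z\in U^j$ with $j<r$, sort the vertices $v\in U$ by non-increasing $w_{j+1}(z,v)$, breaking ties in a fixed way. Let $P(z,s)$ consist of the first $s$ vertices. The \emph{cuts of $z$} are the sets $P(z,s)$ with $s$ admissible. We call them \emph{main cuts} if $z$ is the empty tuple, and \emph{side cuts} otherwise. For graphs, this means the following.
\begin{itemize}
\item A main cut consists of the vertices whose rows in $K$ have the largest $\ell_p$-norms.
\item A side cut of a vertex $u$ consists of the vertices with the largest entries in row $u$.
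\end{itemize}

The best side cut in \cite{KTY24} can be recognized by its size. The quality of our cuts depends on the unknown set $I$, so Algorithm \ref{alg:cut} picks one at random.

\begin{algorithm}[ht]
\caption{$\randomcut(U,K)$}\label{alg:cut}
pick $j\in\{0,\dots,r-1\}$ uniformly\;
pick $z\in U^j$ with probability proportional to $w_j(z)$\;
pick an admissible size $s$ uniformly\;
\Return $P(z,s)$\;
\end{algorithm}

All probabilities here are rationals of polynomial length. With polynomially many random bits we can give every outcome at least half of its stated probability, and this factor does not affect our bounds.

\paragraph{Good cuts}
We want to raise the density of $I$ without losing too many vertices. For nonempty $S\subseteq V$, define
\[
\rho(S)=\frac{|I\cap S|}{|S|}\qquad\text{and}\qquad
\Phi(S)=\rho(S)\,|S|^{1/(p+1)}=\frac{|I\cap S|}{|S|^{p/(p+1)}} .
\]
A cut $S\subseteq U$ is \emph{good} if $\Phi(S)\geq(1+\delta)\Phi(U)$.

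\section{Analyzing a single round}\label{sec:round}

In this section we consider a round with $m=|U|\geq 4t$ in which $J=I\cap U$ is nonempty. Let $K$ and $H$ be as in Algorithm \ref{alg:main}. We first prove that if $\|K\|_p\leq 1+\eta$, then the round makes progress. We then prove that if $\|K\|_p>1+\eta$, then a good cut is reasonably likely to be picked.

\paragraph{Small entries force large entries.}
The next lemma is our version of the positivity argument from \cite{KM23}.

\begin{lemma}\label{lem:positive}
Let $M$ be a nonnegative PSD matrix indexed by $U$, with average entry $a>0$ and row averages $g(u)$. Let $X\subseteq U$ and $\phi>0$ be such that $g(u)g(v)\geq\phi a$ for all $u,v\in X$. For $0\leq\tau\leq\phi$, let $N$ be the number of pairs $(u,v)\in X^2$ with $M(u,v)\leq\tau$. Then
\[
N\leq\frac{2}{(2\phi-\tau)^p}\sum_{u,v\in U}M(u,v)^p .
\]
\end{lemma}
\begin{proof}
Let $\one$ be the all-ones vector, so that $g=M\one/m$ and $a=\one^{T}M\one/m^2$. The Cauchy--Schwarz inequality for the form $M$ gives $(x^{T}g)^2\leq a\,x^{T}Mx$ for every vector $x$. Thus $aM-gg^{T}$ is PSD. Since $g$ is positive on $X$, the matrix
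\[
Q(u,v)=\frac{aM(u,v)}{g(u)g(v)}-1\qquad(u,v\in X)
\]
is well defined and PSD. It satisfies $0\leq 1+Q(u,v)\leq M(u,v)/\phi$.

By the Schur product theorem, every entrywise power of $Q$ is PSD. Hence $\sum_{u,v\in X}Q(u,v)^i\geq 0$ for all $i\geq0$, including odd $i$. Let $b=1-\tau/\phi\in[0,1]$. Each of the $N$ pairs has $Q(u,v)\leq-b$, so for even $i$ the same sum is at least $Nb^i$. By the binomial theorem,
\[
\phi^{-p}\sum_{u,v\in U}M(u,v)^p\;\geq\sum_{u,v\in X}(1+Q(u,v))^p
\;\geq\; N\sum_{i\text{ even}}\binom pi b^i\;\geq\;\frac N2(1+b)^p .
\]
The lemma follows because $\phi(1+b)=2\phi-\tau$.
\end{proof}

\paragraph{A small norm gives progress.}
We apply Lemma \ref{lem:positive} once for graphs, and once for each arity from $2$ to $r$ for hypergraphs.

\begin{lemma}\label{lem:sparse}
If $\|K\|_p\leq 1+\eta$, then $H$ is sparse.
\end{lemma}
\begin{proof}
We start with the size of $H$. Let $x=|H|/m$. The weighted AM--GM inequality gives $x^{1-1/p}\leq x+1/p$. Using H\"older's inequality on $H$, then \eqref{eq:marginal}, and finally $1/p\leq\eta$, we get
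\[
1=\avg_U K_1\leq(1-x)(1-6\eta)+(1+\eta)x^{1-1/p}\leq 1-4\eta+7\eta x .
\]
So $x\geq 4/7$, and in particular
\begin{equation}\label{eq:H}
|H|\geq m/2\geq 2t .
\end{equation}
It remains to bound $e(H)$.

\medskip\noindent\emph{The case $r=2$.}
Apply Lemma \ref{lem:positive} with $M=K$, $X=H$, $\phi=1-12\eta$ and $\tau=0$. This is allowed since $a=1$ and $g=K_1\geq 1-6\eta$ on $H$. Every edge inside $H$ gives two ordered pairs on which $K$ vanishes, so $e(H)\leq m^2\bigl((1+\eta)/(2\phi)\bigr)^p$. By \eqref{eq:constants},
\[
\frac{2\phi}{1+\eta}\geq 2(1-13\eta)=2(1-\eps/4)\geq 2^{1-\eps/2}\geq 2^{c}.
\]
With \eqref{eq:p} and \eqref{eq:H}, we get $e(H)\leq m^2 2^{-cp}\leq m^2/(16t)\leq|H|^2/(4t)$. Thus $H$ is sparse.

\medskip\noindent\emph{The case $r\geq 3$.}
For $1\leq j\leq r$, let $\tau_j=1-6^j\eta\geq 1/2$. Call a tuple $y\in H^j$ \emph{low} if $K_j(y)<\tau_j$, and let $b_jm^j$ be the number of low tuples in $H^j$. By the definition of $H$ we have $b_1=0$. Put $\zeta=\bigl((1+\eta)/(1+2\eta)\bigr)^p$. We claim that
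\begin{equation}\label{eq:low}
b_j\leq 2b_{j-1}+3\zeta\qquad\text{for }2\leq j\leq r .
\end{equation}
Write a low tuple as $(z,u,v)$ with $z\in H^{j-2}$. There are three kinds.
\begin{itemize}
\item One of $(z,u)$ and $(z,v)$ is low. There are at most $2b_{j-1}m^j$ such tuples.
\item We have $K_{j-2}(z)>1+2\eta$. By \eqref{eq:marginal} and Markov's inequality for $K_{j-2}^p$, there are at most $\zeta m^j$ such tuples.
\item We have $K_{j-2}(z)\leq 1+2\eta$, and both $u$ and $v$ belong to $X_z=\{u'\in H\mid K_{j-1}(z,u')\geq\tau_{j-1}\}$.
\end{itemize}
To count the third kind, fix such a $z$ with $X_z$ nonempty, and let $M=K_j(z,\cdot,\cdot)$. By symmetry, $M$ is an average of matrices from (ii), so it is PSD. Its row averages are $g(u)=K_{j-1}(z,u)$, and its average is $a=K_{j-2}(z)$, which is positive because $X_z$ is nonempty. For $u,v\in X_z$,
\[
\frac{g(u)g(v)}{a}\geq\frac{\tau_{j-1}^2}{1+2\eta}\geq\phi,\qquad\text{where }\phi=1-(2\cdot 6^{j-1}+2)\eta .
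\]
Here $\phi\geq\tau_j$ and $2\phi-\tau_j=1+(2\cdot6^{j-1}-4)\eta\geq 1+2\eta$. We apply Lemma \ref{lem:positive} with $X=X_z$ and $\tau=\tau_j$, and sum over $z$. The number of tuples of the third kind is then at most $2(1+2\eta)^{-p}m^j\|K_j\|_p^p\leq 2\zeta m^j$. This proves \eqref{eq:low}, and hence $b_r\leq 3\cdot 2^{r-1}\zeta$.

Since $(1+2\eta)/(1+\eta)\geq 1+\eta/2\geq 2^{\eta/2}=2^{cr}$, we have $\zeta\leq 2^{-crp}\leq(16t)^{-r}$. By (i), every edge inside $H$ gives a low $r$-tuple. Using \eqref{eq:H},
\[
e(H)\leq b_rm^r\leq 3\cdot2^{r-1}(16t)^{-r}(2|H|)^r=\tfrac32\bigl(|H|/(4t)\bigr)^r\leq t\,\bigl(|H|/(2t)\bigr)^r .\qedhere
\]
\end{proof}

\paragraph{Tuples without good cuts.}
Call $z\in U^j$, where $0\leq j<r$, \emph{useful} if at least one of its cuts is good. If $z$ is not useful, then $J$ cannot be concentrated near the front of the order defined by $z$. The next lemma makes this quantitative.

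\begin{lemma}\label{lem:holder}
If $z\in U^j$ is not useful, then
\[
\avg_{v\in J}\,w_{j+1}(z,v)^{1/q}\leq(1+\delta)^3\,w_j(z)^{1/q}.
\]
\end{lemma}
\begin{proof}
Let $g(v)=w_{j+1}(z,v)^{1/q}$ for $v\in U$. By \eqref{eq:tower}, $\|g\|_q=w_j(z)^{1/q}$. Let $v_1,\dots,v_m$ be the order defined by $z$. Write $g_s=g(v_s)$ and $g_{m+1}=0$, so the sequence $g_s$ is non-increasing.

Put $\theta=p/(p+1)$. For an integer $s\in[1,m]$, take an admissible size $s'\in[s,(1+\delta)s]$. The cut $P(z,s')$ is not good, so
\[
\frac{|J\cap P(z,s)|}{|J|}\leq\frac{|J\cap P(z,s')|}{|J|}\leq(1+\delta)(s'/m)^\theta\leq(1+\delta)^2(s/m)^\theta .
\]
Summation by parts now gives
\begin{align*}
\avg_J g&=\sum_{s=1}^m(g_s-g_{s+1})\frac{|J\cap P(z,s)|}{|J|}\\
&\leq(1+\delta)^2\sum_{s=1}^m(g_s-g_{s+1})(s/m)^\theta
=(1+\delta)^2\int_0^1 g_{\lceil my\rceil}\,\theta y^{\theta-1}\,dy .
\end{align*}
By H\"older's inequality, the integral is at most
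\[
\|g\|_q\left(\int_0^1y^{-p/(p+1)}\,dy\right)^{1/p}=(p+1)^{1/p}\,\|g\|_q .
\]
Finally, \eqref{eq:p} gives $(p-1)\delta^2\geq 2$, so $(1+\delta)^p\geq 1+\binom p2\delta^2\geq p+1$. Thus $(p+1)^{1/p}\leq 1+\delta$.
\end{proof}

\paragraph{A large norm gives good cuts.}
We come to the double count. The sum of $K^{p-1}$ over $J^r$ is bounded from below by Lemma \ref{lem:flatten}, and we bound it from above, one coordinate at a time, by Lemma \ref{lem:holder}. For $0\leq j<r$, let $\pi_j$ be the probability that a tuple $z\in U^j$, picked with probability proportional to $w_j(z)$, is useful.

\begin{lemma}\label{lem:side}
If $\|K\|_p>1+\eta$, then $\pi_j>\delta^2\rho(U)^r$ for some $j\in\{0,\dots,r-1\}$.
\end{lemma}

For graphs, the lemma says that either a main cut is good, or the vertices that have a good side cut carry more than a $\delta^2\rho(U)^2$ fraction of the weight.

\begin{proof}
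Let $\lambda=\|K\|_p$ and $\rho=\rho(U)=|J|/m$. Suppose that $\pi_j\leq\delta^2\rho^r$ for all $j<r$. For $0\leq j\leq r$, define
\[
\sigma_j=\avg_{z\in J^j}w_j(z)^{1/q}.
\]
Since $p/q=p-1$, we have $\sigma_0=\lambda^{p-1}$ and $\sigma_r=\avg_{J^r}K^{p-1}$. So \eqref{eq:optimal} states that
\begin{equation}\label{eq:below}
\sigma_r\geq\lambda\sigma_0/(1+\delta).
\end{equation}

Fix $j<r$, and split the average $\sigma_{j+1}$ over $(z,v)\in J^j\times J$ according to whether $z$ is useful. By Lemma \ref{lem:holder}, the terms where $z$ is not useful contribute at most $(1+\delta)^3\sigma_j$.

For the other terms, let $f:U^j\to\{0,1\}$ be the indicator of the useful tuples. By \eqref{eq:tower} and the definition of $\pi_j$, the function $f(z)w_{j+1}(z,v)$ has average $\pi_j\lambda^p$ over $U^{j+1}$. It is nonnegative, so its average over $J^{j+1}$ is at most $\rho^{-(j+1)}\pi_j\lambda^p\leq\delta^2\lambda^p$. By Jensen's inequality and $1<q\leq 2$, the terms where $z$ is useful contribute
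\[
\avg_{(z,v)\in J^{j+1}}\bigl(f(z)w_{j+1}(z,v)\bigr)^{1/q}\leq(\delta^2\lambda^p)^{1/q}\leq\delta\sigma_0 .
\]

We have shown that $\sigma_{j+1}\leq(1+\delta)^3\sigma_j+\delta\sigma_0$. By induction, $\sigma_r\leq(1+\delta)^{4r}\sigma_0$. Together with \eqref{eq:below}, this gives
\[
\lambda\leq(1+\delta)^{4r+1}\leq\exp(5r\delta)=\exp(\eta/2)\leq 1+\eta ,
\]
which is a contradiction.
\end{proof}

We can now state the outcome of a round.

\begin{lemma}\label{lem:round}
A round with $|U|\geq 4t$ and $\rho(U)\geq 1/k$ either makes progress, or picks a good cut with probability $\Omega(1/(k^r\log n))$.
\end{lemma}
\begin{proof}
If the round makes no progress, then $H$ is not sparse, so $\|K\|_p>1+\eta$ by Lemma \ref{lem:sparse}. Algorithm \ref{alg:cut} picks the index $j$ from Lemma \ref{lem:side} with probability $1/r$. It then picks a useful tuple with probability at least $\delta^2/k^r$, and the size of a good cut with probability $\Omega(1/\log n)$.
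\end{proof}

\section{Analysis of the recursion}\label{sec:outer}

A run of good cuts keeps the subproblem large, and it cannot continue for more than $O(\log k)$ rounds. This gives the following theorem.

\begin{theorem}\label{thm:general}
Fix $r\geq 2$ and a rational $\eps\in(0,1]$, and let $c$ be as in \eqref{eq:constants}. Given an integer $k\geq 2$ and an $r$-uniform hypergraph on $n$ vertices with an independent set of size at least $n/k$, we can find an independent set of size $\Omega(n^{c/\log(2k)})$ in time $k^{O(\log k)}n^{O(1)}$, with probability at least $1-2^{-n}$.
\end{theorem}
\begin{proof}
We first analyze Algorithm \ref{alg:main} for a target $t$ satisfying \eqref{eq:pre}, and then choose $t$.

\medskip\noindent\textbf{Size and density of the subproblem.}
Suppose that the first $i\geq 0$ rounds have all picked good cuts, leaving the set $U$. Then
\[
\rho(U)\,|U|^{1/(p+1)}=\Phi(U)\geq(1+\delta)^i\,\Phi(V)\geq(1+\delta)^i\,n^{1/(p+1)}/k .
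\]
Using $|U|\leq n$ for the first bound below, and $\rho(U)\leq 1$ and \eqref{eq:pre} for the second, we get
\begin{equation}\label{eq:invariant}
\rho(U)\geq(1+\delta)^i/k\qquad\text{and}\qquad|U|\geq n/k^{p+1}\geq 4t .
\end{equation}
Thus the next round does not fail its size test, and Lemma \ref{lem:round} applies to it.

\medskip\noindent\textbf{Success of a trial.}
We have $(1+\delta)^d\geq 2^{\delta d}>k$. Since $\rho(U)\leq1$, it follows from \eqref{eq:invariant} that the $d$ rounds cannot all pick good cuts. So a trial makes progress provided that every cut it picks is good. By Lemma \ref{lem:round} and $d=O(\log k)$, this happens with probability at least
\[
(k\log n)^{-O(\log k)}\geq k^{-O(\log k)}\,n^{-O(1)} .
\]
The inequality uses $2\log k\cdot\log\log n\leq(\log k)^2+(\log\log n)^2$. A trial takes polynomial time, and $k^{O(\log k)}n^{O(1)}$ independent trials bring the failure probability below $2^{-n}$.

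\medskip\noindent\textbf{Choice of $t$.}
Let $B=4/c+3/\delta^2+2$, which is a constant. By \eqref{eq:p}, $p+1\leq(\log t)/c+B$. Since $c\leq 1$ and $B\geq 2$,
\[
\log(4t\,k^{p+1})=2+\log t+(p+1)\log k\leq\bigl((\log t)/c+B\bigr)\log(2k).
\]
Hence \eqref{eq:pre} holds for every power of two $t$ with $1\leq t\leq 2^{-cB}n^{c/\log(2k)}$. We use the largest power of two that satisfies \eqref{eq:pre}. If there is none, then $n^{c/\log(2k)}=O(1)$, and we return a single vertex.
\end{proof}

For graphs we have $c\geq 1-\eps$, so Theorem \ref{thm:general} contains Theorem \ref{thm:main}. It also contains the first statement of Theorem \ref{thm:hyper}. If all trials fail, we return a single vertex. The output is then always independent, and the time bound holds, even when the input has no independent set of size $n/k$.

\begin{proof}[Proof of Theorem \ref{thm:ratio} and the rest of Theorem \ref{thm:hyper}]
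We prove the ratio $O(n/2^{2\sqrt{c\log n}})$ for every $r\geq 2$. This suffices, since $2\sqrt c=2/\sqrt{1+\eps}\geq 2-\eps$ for graphs.

For independent set, run the algorithm of Theorem \ref{thm:general} with $k=2^i$ for $i=1,\dots,\lceil2\sqrt{\log n}\,\rceil$, and return the largest set found. Each of these values has $k^{O(\log k)}=n^{O(1)}$. Let $\alpha$ be the size of a maximum independent set. If $\alpha<n/2^{2\sqrt{\log n}}$, then a single vertex achieves the ratio. Otherwise one of our values of $i$ satisfies $n/2^i\leq\alpha\leq n/2^{i-1}$. That run finds $\Omega(2^{c\log n/(i+1)})$ vertices, so the ratio is
\[
O\Bigl(n\big/2^{(i+1)+c\log n/(i+1)}\Bigr)\leq O\Bigl(n\big/2^{2\sqrt{c\log n}}\Bigr)
\]
by the AM--GM inequality. For clique, we apply this to the complement graph.

For coloring, let $\chi$ be the chromatic number. While the number $m$ of uncolored vertices exceeds $n/2^{\sqrt{\log n}}$, run the independent set algorithm on them and give the result a new color. These vertices contain an independent set of size at least $m/\chi$, and $\sqrt{\log m}\geq\sqrt{\log n}-1$. So with high probability, every new color class has size $\Omega(2^{2\sqrt{c\log n}}/\chi)$. At the end, give each remaining vertex its own color if there are at most $n/2^{2\sqrt{\log n}}$ of them. If there are more, keep extracting independent sets until this holds. The bound on the class sizes remains valid, because $m>n/2^{2\sqrt{\log n}}$ still gives $\sqrt{\log m}\geq\sqrt{\log n}-2$. In total we use $O(\chi\, n/2^{2\sqrt{c\log n}})$ colors.
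\end{proof}

Randomness enters only through \randomcut. On small subgraphs we can afford to try all its outcomes.

\begin{theorem}\label{thm:det}
For every fixed $r\geq2$, maximum independent set and minimum coloring of $r$-uniform hypergraphs can be approximated within a factor $n/2^{\Omega((\log n)^{1/3})}$ in deterministic polynomial time.
\end{theorem}
\begin{proof}
On an input with $m$ vertices, each round has $m^{O(1)}$ possible cuts. Trying all of them makes Theorem \ref{thm:general} deterministic, with running time $m^{O(\log k)}$.

For large $n$, let $L=\lceil(\log n)^{1/3}\rceil$ and $k=2^L$. Partition $V$ into blocks with sizes between $2^{L^2}$ and $2^{L^2+1}$, and run the deterministic algorithm on every block. This takes time $2^{O(L^3)}n^{O(1)}=n^{O(1)}$. If $\alpha\geq n/k$, then a maximum independent set has density at least $1/k$ in some block, and we find $2^{\Omega(L)}$ independent vertices there. If $\alpha<n/k$, then a single vertex achieves the ratio. For coloring, we extract independent sets until at most $\sqrt n$ vertices remain, and give these distinct colors.
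\end{proof}

Finally, we recall why it would be difficult to improve on the order $\sqrt{\log n}$ of the exponent. The following reduction is Blum's \cite{Blum91}; see also \cite{KP06}. We include a proof to make the constants explicit.

\begin{proposition}\label{prop:blum}
Let $b>3$ be a constant, and suppose that maximum independent set in $N$-vertex graphs can be approximated within a factor $O(N/2^{b\sqrt{\log N}})$ in randomized polynomial time. Then 3-colorable $n$-vertex graphs can be colored with $O(n^{9/b^2}\log n)$ colors in randomized time $n^{O(\log n)}$.
\end{proposition}
\begin{proof}
Let $\gamma=9/b^2$. It suffices to find an independent set of size $n^{1-\gamma}$ for large $n$, since we can then remove it and repeat. Let $\ell=\lceil\log n\rceil$, and sample $N=\lceil n^{\gamma\ell}\rceil$ uniform $\ell$-tuples of vertices independently. Join two samples if their entries together span an edge.

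With probability $1-o(1)$, at least $N/(2\cdot3^\ell)$ samples lie inside the largest color class. The approximation algorithm then returns $\Omega(2^{b\sqrt{\log N}}/3^\ell)=\Omega(n^{1.4})$ pairwise non-adjacent samples. Their entries form an independent set $S$ of the original graph.

A fixed set of fewer than $n^{1-\gamma}$ vertices contains at most $2$ samples in expectation. So it contains $n$ or more samples with probability at most $2^n/n!$. By a union bound over the at most $2^n$ such sets, $|S|\geq n^{1-\gamma}$ with probability $1-o(1)$.
\end{proof}

\end{document}
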